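# Sub-Riemannian length minimizers that are not $C^2$: second order optimality conditions and Hölder exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the regularity of shortest paths for a class of polynomial sub-Riemannian structures of rank two. By means of an iterated Goh transform, we obtain a second order sufficient condition for abnormal curves whose Legendre coefficient vanishes at a point. For a family of structures on $\mathbb R^{k+3}$ it matches a necessary condition, and it gives length minimizers of class $C^{1,1/(2k)}$ and no better. Hence minimizers need not be $C^2$, already in dimension four, and no Hölder exponent is common to the velocities of all minimizers, even in Carnot groups. An example in the appendix has infinite total curvature.

## 1. Introduction

This article concerns the regularity of sub-Riemannian length minimizers, parametrized by arc length. Normal minimizers are smooth. Abnormal ones exist, as Montgomery showed [16], and the maximum principle gives no regularity for them. How regular they must be is a basic question of the subject; see Agrachev [1, Problem II].

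On the positive side, Leonardi and Monti [13] and Hakavuori and Le Donne [12] excluded corners. It follows from [13] that minimizers are smooth in Carnot groups of rank two and step at most four. Minimizers are $C^1$ in rank two and step at most four [5], and in analytic structures of dimension three [6]. Monti [17] obtained $C^{1,\theta}$ regularity in a class of Carnot groups. Sussmann [20] proved analyticity on an open dense set of times for analytic structures, and Lokutsievskiy and Zelikin [15] proved Hölder continuity of the velocity in an integral sense.

On the negative side, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo [8] found a minimizer that is $C^2$ but not $C^3$. Rossi, Schiavoni Piazza and Socionovo [18] obtained interior singularities and branching, also in Carnot groups. Socionovo [19] showed that $C^2$ regularity does hold in a class of structures generalizing that of [8]. To our knowledge, all minimizers exhibited so far are $C^2$.

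Our method comes from singular optimal control. Aronna, Bonnans and Kröner [4], following [3], treat problems whose second variation is not coercive in the control. They apply the Goh transform [11], which replaces the control variation by its primitive, and they measure all remainders in the resulting weak norm. Second order conditions for abnormal geodesics with a nondegenerate Legendre coefficient are found in [2, 9], and more recently in [7]. Here we iterate the transform, and we let the coefficient vanish at one point, where the curve loses its regularity.

We prove the following.

1. For every $k\ge1$, a polynomial structure of rank two on $\mathbb R^{k+3}$ has a minimizer of class $C^{1,1/(2k)}$, with no better exponent at an interior point. In particular, **minimizers need not be $C^2$, and there is no $\theta>0$ such that all minimizers are $C^{1,\theta}$.**
2. The same holds in the free Carnot group of rank two and step $2k+3$, hence already in step five.
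3. Within our family of curves, the threshold $1/(2k)$ is exact.
4. The velocity of a minimizer need not have bounded variation.

All our curves are $C^1$. We do not decide whether every minimizer is $C^1$.

Two further ideas are borrowed. A coordinate with $dz=P^2dx$, where $P$ vanishes on a singular curve, is used in [8]. Comparing the maximum of $P$ with the amount of backward motion goes back to Liu and Sussmann [14]. The new ingredient is to take for $P$ a singular differential operator acting on a high order primitive of the control. This makes backward motion inefficient, and it reduces the estimate of the length to an adjoint equation.

Section 2 describes the problem. Necessary conditions are treated in Section 3 and sufficient ones in Section 4, which contains the main results. Appendix A deals with Lie brackets and Carnot groups, and Appendix B with the example of item 4.

### Notation

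We write $x_\pm:=\max(\pm x,0)$. A dot denotes the derivative with respect to the time $t$, and a prime the derivative with respect to $x$. The norm of $L^p$ is $\|\cdot\|_p$, and $|I|$ is the Lebesgue measure of $I\subset\mathbb R$. A curve is $C^{1,\theta}$ if its velocity is Hölder continuous with exponent $\theta$. Unless stated otherwise, the constants $C$ depend on the data, but not on the parameters $S,h$ or on the competing trajectory.

## 2. Statement of the problem and main assumptions

### 2.1. Setting

Fix integers $1\le m\le k$ and real polynomials $a_0,\dots,a_m$, and set
$$
\mathcal LZ:=\sum_{i=0}^m a_iZ^{(i)},\qquad \mathcal L^*\psi:=\sum_{i=0}^m(-1)^i(a_i\psi)^{(i)},\qquad j:=k-m+1 .
$$
The state is $q=(x,y_0,\dots,y_k,z)\in\mathbb R^{k+3}$ and the control is $u=(u_1,u_2)$. With $P:=\sum_{i=0}^m a_i(x)y_{k-i}$, the *state equation* reads
$$
\dot x=u_1,\qquad \dot y_0=u_2,\qquad \dot y_i=y_{i-1}u_1\quad(1\le i\le k),\qquad \dot z=P^2u_1. \tag{2.1}
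$$
Equivalently, $\dot q=u_1X_1+u_2X_2$, where
$$
X_1:=\partial_x+\sum_{i=1}^k y_{i-1}\partial_{y_i}+P^2\partial_z,\qquad X_2:=\partial_{y_0}.
$$
The system is triangular, so every integrable control gives a global solution, called a *trajectory*. We declare $X_1,X_2$ orthonormal, so the length of a trajectory is $\int|u|\,dt$.

For $Z\in C^{k+1}$, a *lift* of $Z$ is a curve $x\mapsto(x,Z^{(k)},\dots,Z',Z,z)$ with $z'=(\mathcal LZ)^2$. It is a trajectory with control $(1,Z^{(k+1)})$.

**Hypothesis 2.1.** We assume throughout that:

1. $a_m(0)=0$, and the polynomial $\mathcal L^*a_0$ is not identically zero;
2. a function $Y\in C^{k+1}(\mathbb R)$ is given with $\mathcal LY=0$, and $\varphi:=Y^{(k)}$ satisfies $\varphi'(0)=0$.

By Lemma A.1, the fields $X_1,X_2$ are then bracket generating, so they define a sub-Riemannian structure.

The *nominal trajectory* $\bar q$ is the lift of $Y$ with $z\equiv0$. For $S>0$ we consider the problem
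$$
\text{minimize the length among the trajectories from }\bar q(-S)\text{ to }\bar q(S). \tag{$\mathrm P_S$}
$$
A trajectory with these endpoints is *admissible*. In estimates we parametrize it by arc length on $[0,L]$, so that $|u|=1$ a.e. The length and the unit control of the nominal trajectory are
$$
\bar L:=\int_{-S}^S\sqrt{1+\varphi'^2}\,dx,\qquad n=(n_1,\sigma):=\frac{(1,\varphi')}{\sqrt{1+\varphi'^2}} .
$$

### 2.2. Power curves

Let $k\ge1$, $\theta\in(0,1)$ and $\alpha:=1+\theta$. We denote by $\Sigma_{k,\theta}$ the structure given by
$$
m=1,\qquad \mathcal LZ=xZ'-(\alpha+k)Z,\qquad P=xy_{k-1}-(\alpha+k)y_k .
$$
Here $j=k$. Given $(c_+,c_-)\ne(0,0)$, let
$$
\varphi(x):=c_+x_+^\alpha+c_-x_-^\alpha,
$$
and let $Y$ be obtained by integrating $\varphi$ from $0$, $k$ times. Then $Y$ is positively homogeneous of degree $\alpha+k$, so $\mathcal LY=0$. Since $\mathcal L^*a_0=(\alpha+k)(\alpha+k+1)$, Hypothesis 2.1 holds. We call the corresponding $\bar q$ a *power curve*.

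### 2.3. First order optimality conditions

The increment of $z$ is $\int P^2u_1\,dt$, and $P$ vanishes along $\bar q$. This component of the endpoint map therefore has zero derivative at the nominal control. In other words, $\bar q$ is an abnormal extremal with costate $dz$, whatever the regularity of $\varphi'$. Its optimality has to be decided at second order.

## 3. Second order necessary conditions

We first express the constraints and the cost in the variables of the Goh transform. We then derive a necessary condition for power curves, which Section 4 shows to be sufficient.

### 3.1. Goh transform

Given an admissible trajectory, define the control variation and its successive primitives by
$$
v:=u_2-\varphi'(x)u_1,\qquad w_0(t):=\int_0^tv\,d\tau,\qquad w_i(t):=\int_0^tw_{i-1}u_1\,d\tau\quad(1\le i\le k).
$$
By (2.1) and the initial condition, $w_i=y_i-Y^{(k-i)}(x)$. The endpoint conditions then give
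$$
w_i(0)=w_i(L)=0,\qquad 0\le i\le k. \tag{3.1}
$$
We measure the deviation from the nominal trajectory by
$$
E:=\frac12\int_0^L|u-n(x)|^2dt .
$$

### 3.2. Goh transform of the quadratic form and of the length

**Lemma 3.1.** *Along any admissible trajectory,*
$$
P=\sum_{i=0}^ma_i(x)w_{k-i},\qquad \int_0^LP^2u_1\,dt=0, \tag{3.2}
$$
$$
L-\bar L=E+\int_0^L\sigma(x)v\,dt. \tag{3.3}
$$

*Proof.* The first identity follows from $\mathcal LY=0$, and the second from $z(0)=z(L)=0$. Since $|u|=|n|=1$, we have
$$
1=\tfrac12|u-n|^2+n\cdot u=\tfrac12|u-n|^2+\sqrt{1+\varphi'(x)^2}\;\dot x+\sigma(x)v .
$$
Integration over $[0,L]$ gives (3.3). ∎

**Remark 3.2.** When $u_1>0$, we may use $x$ as time. The integral in (3.2) becomes $\int(\mathcal Lw_k)^2dx$, which is the second variation associated with the costate $dz$. Its leading term is $a_m^2w_{j-1}^2$. Thus $j$ integrations of $v$ are needed before a Legendre coefficient appears, and that coefficient vanishes at $x=0$. Admissible trajectories other than $\bar q$ must move backwards in $x$.

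### 3.3. Second order necessary condition

**Theorem 3.3.** *If a power curve of $\Sigma_{k,\theta}$ solves $(\mathrm P_S)$ for some $S>0$, then $\theta\ge1/(2k)$.*

*Proof.* In this proof the constants may depend on $S$.

**(a) A shortcut.** The function $\varphi'$ is not a polynomial on a half-line where it is nonzero. Hence there is $\xi\in C_c^\infty(\mathbb R\setminus\{0\})$ with $\int\varphi'\xi^{(k+1)}dx<0$. Multiplying $\xi$ by a small positive number, we may assume that
$$
\kappa:=-\int\Big(\varphi'\xi^{(k+1)}+\tfrac12(\xi^{(k+1)})^2\Big)dx>0 .
$$
For small $h>0$, let $Y_h:=Y+h^{\alpha+k}\xi(\cdot/h)$. It equals $Y$ outside $(-S/2,S/2)$.

The second derivative of $p\mapsto\sqrt{1+p^2}$ is at most $1$, and $\sigma(hx)=h^\theta\varphi'(x)+O(h^{3\theta})$ on the support of $\xi$. So the lift of $Y_h$ starting from $\bar q(-S)$ has length at most
$$
\bar L-(\kappa+o(1))h^{2\theta+1}.
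$$
It ends at $\bar q(S)$, except that its last coordinate is
$$
z_h=h^{2\theta+2k+3}\int(\mathcal L\xi)^2dx .
$$

**(b) Restoring the last coordinate.** Take $x_0:=S/2$, $0<r<S/2$ and a nonzero $\zeta\in C_c^\infty(0,1)$. When the trajectory reaches $x=x_0+r$, let it run back to $x_0$ along a lift of $Y+r^{k+1}\zeta((\cdot-x_0)/r)$, and then forward again along a lift of $Y$. This detour adds at most $Cr$ to the length. Its only effect on the endpoint is to lower $z$ by
$$
r^{2k+1}\int_0^1\big((x_0+r\tau)\zeta'(\tau)-(\alpha+k)r\zeta(\tau)\big)^2d\tau=r^{2k+1}\big(x_0^2\|\zeta'\|_2^2+O(r)\big).
$$
By continuity, this equals $z_h$ for some $r\le Ch^{(2\theta+2k+3)/(2k+1)}$. The resulting trajectory is admissible.

If $\theta<1/(2k)$, then $(2\theta+2k+3)/(2k+1)>2\theta+1$. For small $h$, the trajectory is therefore shorter than $\bar q$. ∎

## 4. Second order sufficient conditions

**Definition 4.1.** The nominal trajectory satisfies the *quadratic growth condition* for $(\mathrm P_S)$ if $\bar L\le3S$ and
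$$
L-\bar L\ge E/2\quad\text{for every admissible trajectory with }L\le 3S. \tag{4.1}
$$

This condition implies that $\bar q$ is the unique solution of $(\mathrm P_S)$, up to reparametrization. Indeed, $L\le\bar L$ forces $E=0$. Then $\dot x=n_1(x)>0$ and $v=0$, so all the $w_i$ vanish, and so do $P$ and $z$.

The next assumption asks that the coefficient $\sigma$ in (3.3) be well approximated by functions for which an adjoint equation has a solution of controlled size. Norms are taken over $[-1,1]$.

**Hypothesis 4.2.** For each $h\in(0,1]$ there are $\eta_h\in C^{k+1}([-1,1])$ and $\psi_h\in C^m([-1,1])$ such that:

1. $\|\sigma-\eta_h\|_2^2\le h$, and $\|\sigma-\eta_h\|_\infty\to0$ as $h\to0$;
2. $\mathcal L^*\psi_h=(-1)^{k+1}\eta_h^{(k+1)}$;
3. $\|\psi_h\|_2^2+h\|\psi_h\|_\infty^2\le Ch^{1-2j}$.

**Theorem 4.3.** *Under Hypotheses 2.1 and 4.2, the nominal trajectory satisfies the quadratic growth condition for $(\mathrm P_S)$ whenever $S$ is small enough.*

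For power curves, this leaves no gap with Theorem 3.3.

**Theorem 4.4.** *Let $\bar q$ be a power curve of $\Sigma_{k,\theta}$.*

*a) If $\theta\ge1/(2k)$, then $\bar q$ is the unique solution of $(\mathrm P_S)$ for all small $S$.*

*b) If $\theta<1/(2k)$, then $\bar q$ solves $(\mathrm P_S)$ for no $S>0$.*

**Corollary 4.5.** *Let $k\ge1$. There is a length minimizer whose arc length parametrization is $C^{1,1/(2k)}$, and which near one of its interior points is not $C^{1,\theta'}$ for any $\theta'>1/(2k)$, in each of the following spaces:*

*(i) a polynomial sub-Riemannian structure of rank two on $\mathbb R^{k+3}$;*

*(ii) the free Carnot group of rank two and step $s$, for every $s\ge2k+3$.*

For instance, take $k=1$ and the orthonormal frame
$$
X_1=\partial_x+y_0\partial_{y_1}+\big(xy_0-\tfrac52y_1\big)^2\partial_z,\qquad X_2=\partial_{y_0}
$$
on $\mathbb R^4$. The curve $x\mapsto(x,\,x_+^{3/2},\,\tfrac25x_+^{5/2},\,0)$ is length minimizing near $x=0$, and it is not $C^2$.

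The proofs occupy the rest of the section. In Sections 4.1–4.3 we take $S\le1/2$ so small that $|\varphi'|\le1/2$ on $[-2S,2S]$. Then $\bar L\le\sqrt5\,S\le3S$. We consider an admissible trajectory with $L\le3S$. It satisfies $L\ge2S$ and $|x(t)|\le2S\le1$.

### 4.1. Estimates of the backward motion

Set $N:=\{t\in[0,L]:u_1(t)<1/2\}$.

**Lemma 4.6.** *We have:*

*(i) $|N|\le20E$ and $\|v\|_2^2\le3E$;*

*(ii) if $I\subset[0,L]$ is an interval with $|I|\ge120E$, then $|x(I)|\ge|I|/4$;*

*(iii) if $F\ge0$ is continuous on $[-1,1]$, then*
$$
\int_0^LF(x(t))\,dt\le2\int_{-1}^1F\,dx+60E\|F\|_\infty .
$$

*Proof.* Along the trajectory, $n_1\ge2/\sqrt5$. Thus $|u-n|>1/3$ on $N$, which bounds $|N|$. Also $|v|=|\det(n,u-n)|/n_1\le|u-n|/n_1$, which bounds $\|v\|_2$.

Next, $1\le2u_1+3\cdot\mathbf 1_N$ a.e. Integrating over $I$ gives $\int_I\dot x\,dt\ge|I|/2-30E$, and (ii) follows. For (iii), multiply the same inequality by $F(x)$, integrate, and use $\int_0^LF(x)\dot x\,dt=\int_{-S}^SF\,dx$. ∎

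### 4.2. A refined estimate in the weak norm

**Proposition 4.7.** *There is $K\ge120$, depending only on $j$, such that $0<KE\le L$ implies*
$$
\int_0^LP^2|u_1|\,dt\le CS^2E^{2j+1}. \tag{4.2}
$$

*Proof.* **(a) The sign constraint.** Let $M:=\max_{[0,L]}|P|$. By (3.2) and Lemma 4.6(i),
$$
\int_0^LP^2|u_1|\,dt=2\int_0^LP^2(u_1)_-\,dt\le2|N|M^2\le40EM^2. \tag{4.3}
$$
It remains to show that $M^2\le CS^2E^{2j}$.

**(b) Derivatives of $P$.** For $0\le l\le j-1$, write $(\mathcal LZ)^{(l)}=\sum_{i=0}^{m+l}a_{l,i}Z^{(i)}$. The $a_{l,i}$ are polynomials, and $a_{l,m+l}=a_m$. Set
$$
P_l:=\sum_{i=0}^{m+l}a_{l,i}(x)w_{k-i},
$$
so that $P_0=P$. If $l\le j-2$, then $P_l$ does not involve $w_0$, and hence $\dot P_l=P_{l+1}u_1$. For the last index,
$$
\dot P_{j-1}=a_m(x)v+u_1\sum_{i=0}^kb_i(x)w_i,
$$
with polynomials $b_i$. Now $|a_m(x)|\le CS$ because $a_m(0)=0$, and $\|w_i\|_2\le L^{i+1}\|v\|_2$. By Lemma 4.6(i),
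$$
A:=\|\dot P_{j-1}\|_2\le CSE^{1/2}. \tag{4.4}
$$

**(c) Taylor's formula along the trajectory.** Choose $t_0$ with $|P(t_0)|=M$, and an interval $I\subset[0,L]$ of length $\ell:=KE$ containing $t_0$. For $t\in I$, the derivative of
$$
\tau\mapsto\sum_{l=0}^{j-1}P_l(\tau)\frac{(x(t)-x(\tau))^l}{l!}
$$
telescopes. Integrating it from $t_0$ to $t$ gives $P(t)=\pi(x(t))+R(t)$, where
$$
\pi(\xi):=\sum_{l=0}^{j-1}P_l(t_0)\frac{(\xi-x(t_0))^l}{l!},\qquad R(t):=\int_{t_0}^t\frac{(x(t)-x(\tau))^{j-1}}{(j-1)!}\,\dot P_{j-1}(\tau)\,d\tau .
$$
No monotonicity of $x$ is needed here. Since $|\dot x|\le1$, we have $|R|\le\ell^{j-1/2}A$ on $I$.

**(d) Conclusion.** By equivalence of norms and scaling, there is $C_j\ge1$ such that
$$
\max_J\pi^2\le \frac{C_j}{|J|}\int_J\pi^2dx
$$
for every interval $J$ and every polynomial $\pi$ of degree less than $j$. Set $K:=640C_j$ and $J:=x(I)$. Lemma 4.6(ii) gives $|J|\ge\ell/4$. Moreover, $|\pi(x(t_0))|=M$ and $\int_J\pi^2dx\le\int_I\pi(x)^2|u_1|\,dt$. Using (4.3), we obtain
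$$
M^2\le\frac{8C_j}{\ell}\int_I(P^2+R^2)|u_1|\,dt\le\frac{8C_j}{\ell}\big(40EM^2+\ell^{2j}A^2\big)=\frac{M^2}2+8C_j\ell^{2j-1}A^2 .
$$
Together with (4.4), this gives $M^2\le CS^2E^{2j}$. ∎

The following identity allows us to apply (4.2) to the last term of (3.3).

**Lemma 4.8.** *Let $\eta\in C^{k+1}([-1,1])$ and $\psi\in C^m([-1,1])$ satisfy $\mathcal L^*\psi=(-1)^{k+1}\eta^{(k+1)}$. Then*
$$
\int_0^L\eta(x)v\,dt=\int_0^L\psi(x)Pu_1\,dt .
$$

*Proof.* For $G\in C^1([-1,1])$ and $0\le i\le k$, integration by parts and (3.1) give
$$
\int_0^L G(x)\dot w_i\,dt=-\int_0^L G'(x)w_iu_1\,dt .
$$
Recall that $v=\dot w_0$ and $w_iu_1=\dot w_{i+1}$ for $i<k$. Applying the formula repeatedly, and using (3.2), we get
$$
\int_0^L\eta(x)v\,dt=(-1)^{k+1}\int_0^L\eta^{(k+1)}(x)w_ku_1\,dt,\qquad
\int_0^L\psi(x)Pu_1\,dt=\int_0^L(\mathcal L^*\psi)(x)w_ku_1\,dt .
$$
The right-hand sides coincide. ∎

### 4.3. Proof of Theorem 4.3

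By (3.3), it suffices to show that, for small $S$,
$$
\Big|\int_0^L\sigma(x)v\,dt\Big|\le\frac E2. \tag{4.5}
$$
If $E=0$, then $v=0$ and (4.5) holds. Otherwise we distinguish two cases.

**Case 1: $KE>L$.** By the Cauchy–Schwarz inequality and Lemma 4.6(i), the left-hand side of (4.5) is at most
$$
(3LE)^{1/2}\max_{[-2S,2S]}|\sigma|\le(3K)^{1/2}E\max_{[-2S,2S]}|\sigma| .
$$
Since $\sigma$ is continuous and $\sigma(0)=0$, (4.5) holds for small $S$.

**Case 2: $KE\le L$.** Apply Hypothesis 4.2 with $h:=E/100$. Note that $h\le S$. By Lemma 4.6(iii), for small $S$,
$$
\int_0^L(\sigma-\eta_h)^2(x)\,dt\le\frac E{50}+60E\|\sigma-\eta_h\|_\infty^2\le\frac E{48}.
$$
Since $\|v\|_2^2\le3E$, it follows that
$$
\Big|\int_0^L(\sigma-\eta_h)(x)v\,dt\Big|\le\frac E4. \tag{4.6}
$$
Lemma 4.6(iii) also gives
$$
\int_0^L\psi_h(x)^2dt\le2\|\psi_h\|_2^2+6000h\|\psi_h\|_\infty^2\le CE^{1-2j}.
$$
By Lemma 4.8, the Cauchy–Schwarz inequality and Proposition 4.7,
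$$
\Big|\int_0^L\eta_h(x)v\,dt\Big|\le\Big(\int_0^L\psi_h(x)^2dt\Big)^{1/2}\Big(\int_0^LP^2|u_1|\,dt\Big)^{1/2}\le CSE .
$$
For small $S$ this is at most $E/4$. Adding (4.6) proves (4.5). ∎

### 4.4. Proof of Theorem 4.4 and Corollary 4.5

We construct $\eta_h$ by truncation. The statement is slightly more general than needed here, in view of Appendix B.

**Lemma 4.9.** *Suppose that $\varphi$ is smooth away from $0$ and that, for some $\theta\in(0,1]$ and $b\ge1$,*
$$
|\varphi^{(i+1)}(x)|\le C|x|^{\theta-bi},\qquad 0<|x|\le1,\quad 0\le i\le k+1 .
$$
*Then there is $C_1\ge1$ with the following property. For $h\in(0,1]$, define $\rho\in(0,1]$ by $C_1\rho^{2\theta+1}=h$. There are smooth functions $\eta_h$ satisfying item 1 of Hypothesis 4.2, such that $f_h:=(-1)^{k+1}\eta_h^{(k+1)}$ vanishes on $[-\rho/2,\rho/2]$ and*
$$
\|f_h\|_2^2+h\|f_h\|_\infty^2\le Ch\rho^{-2b(k+1)}. \tag{4.7}
$$

*Proof.* By the chain rule, $|\sigma^{(i)}(x)|\le C|x|^{\theta-bi}$ for $0\le i\le k+1$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-1/2,1/2]$ and to $1$ outside $[-1,1]$. Set $\eta_h:=\chi(\cdot/\rho)\sigma$.

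Then $\sigma-\eta_h$ is supported in $[-\rho,\rho]$ and bounded by $C\rho^\theta$. This gives item 1 for a suitable $C_1$. By Leibniz's rule, $|f_h(x)|\le C|x|^{\theta-b(k+1)}$ for $\rho/2\le|x|\le1$. The exponent is at most $-1$, and (4.7) follows. ∎

We shall also use that, by Minkowski's inequality on $[-1,1]$,
$$
\Big\|\int_0^1r^\beta|f(r\,\cdot)|\,dr\Big\|_p\le\|f\|_p\qquad\text{for }\beta\ge\tfrac12,\ p\in\{2,\infty\}. \tag{4.8}
$$

*Proof of Theorem 4.4.* Part b) is Theorem 3.3. For a), apply Lemma 4.9 with $b=1$ and set
$$
\psi_h(x):=-\int_0^1r^{\alpha+k}f_h(rx)\,dr .
$$
This function is smooth, and
$$
\mathcal L^*\psi_h=-x\psi_h'-(\alpha+k+1)\psi_h=\int_0^1\frac{d}{dr}\big(r^{\alpha+k+1}f_h(rx)\big)\,dr=f_h .
$$
By (4.7) and (4.8),
$$
\|\psi_h\|_2^2+h\|\psi_h\|_\infty^2\le Ch^{1-2(k+1)/(2\theta+1)} .
$$
If $\theta\ge1/(2k)$, then $(k+1)/(2\theta+1)\le k=j$. So Hypothesis 4.2 holds, and Theorem 4.3 applies. ∎

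*Proof of Corollary 4.5.* Take $\theta=1/(2k)$, $c_+=1$ and $c_-=0$. By Theorem 4.4, the power curve is minimizing on $[-S,S]$ for small $S$. Its arc length is a bi-Lipschitz function of $x$, and its unit control is $n(x)$. The function $n$ is $\theta$-Hölder, while $\sigma(0)=0$ and $\sigma(x)\sim\alpha x^\theta$ as $x\downarrow0$. This proves (i).

With the weights of Lemma A.2, $P^2$ has degree $2k+2$. That lemma gives a minimizer with the same control in each of the groups in (ii). The components of its velocity in the left invariant frame are those of the control, so its regularity is the same. ∎

## Appendix A. Lie brackets and Carnot groups

**Lemma A.1.** *If $\mathcal L^*a_0\not\equiv0$, then $X_1,X_2$ are bracket generating on $\mathbb R^{k+3}$.*

*Proof.* Let $D:=\partial_x+\sum_{i=1}^ky_{i-1}\partial_{y_i}$, $V_0:=X_2$ and $V_{i+1}:=[V_i,X_1]$. By induction,
$$
V_i=\partial_{y_i}+g_i\partial_z\quad(0\le i\le k),\qquad V_{k+1}=g_{k+1}\partial_z,
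$$
where $g_0=0$ and $g_{i+1}=\partial_{y_i}(P^2)-Dg_i$. Hence
$$
g_{k+1}=2\sum_{l=0}^m(-D)^l(a_lP).
$$
This function is linear in $y$, and its coefficient of $y_k$ is $2\mathcal L^*a_0$. Therefore $[V_k,V_{k+1}]=2(\mathcal L^*a_0)(x)\,\partial_z$.

Further brackets with $X_1$ differentiate this polynomial, so $\partial_z$ belongs to the generated Lie algebra. The fields $X_1,V_0,\dots,V_k,\partial_z$ form a basis at every point. ∎

The next lemma is the usual lifting argument; compare [18]. We use the classical fact that the free Carnot group of step $s$ is the group of signatures of paths truncated at order $s$ [10, Chapter 7]. In particular, two controls steering the identity to the same point have the same iterated integrals of order at most $s$.

**Lemma A.2.** *Give $x$ the weight $1$ and $y_i$ the weight $i+1$. Let $s\ge k+1$ exceed the weighted degree of $P^2$. Then the control of a minimizer of (2.1) also generates a minimizer in the free Carnot group of rank two and step $s$.*

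*Proof.* Give $z$ the weight $s$. Each of $X_1,X_2$ lowers the weighted degree of a polynomial by at least one. So any product of $s+1$ of these fields annihilates all coordinate functions.

Iterating the fundamental theorem of calculus, we see that the endpoint of a trajectory of (2.1) depends only on its initial point and on the iterated integrals of the control of order at most $s$. A shorter competitor in the group would thus give a shorter competitor for (2.1). ∎

## Appendix B. An example

We apply Theorem 4.3 to an oscillating curve. Take $k=6$ and $m=2$, so that $j=5$, and let
$$
\mathcal LZ:=x^4Z''-28x^3Z'+(1+210x^2)Z,\qquad Y(x):=x^{15}\sin(1/x),\quad Y(0):=0 .
$$

**Proposition B.1.** *For these data, $\bar q$ is the unique solution of $(\mathrm P_S)$ in $\mathbb R^9$ for all small $S$. Its velocity does not have bounded variation, and its projection on the $(x,y_0)$-plane has infinite total curvature. A minimizer with the same control exists in the free Carnot group of rank two and step $19$.*

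*Proof.* **(a) Hypothesis 2.1.** We have $a_2(0)=0$ and $(\mathcal L^*a_0)(0)=1$. For $x\ne0$,
$$
\mathcal LZ=x^{18}(x^{-14}Z)''+Z,\qquad \mathcal L^*\psi=x^{-14}(x^{18}\psi)''+\psi .
$$
The functions $x\sin(1/x)$ and $x\cos(1/x)$ solve $V''+x^{-4}V=0$, so $\mathcal LY=0$ for $x\neq0$. Since $Y^{(i)}=O(|x|^{15-2i})$, we have $Y\in C^7(\mathbb R)$ and $\varphi'(0)=Y^{(7)}(0)=0$. The equation $\mathcal LY=0$ then holds at $0$ as well.

**(b) Hypothesis 4.2.** Lemma 4.9 applies with $\theta=1$ and $b=2$, so that $h=C_1\rho^3$. With $\Psi:=x^{18}\psi$, the equation $\mathcal L^*\psi=f_h$ becomes $\Psi''+x^{-4}\Psi=x^{14}f_h$. By variation of constants, it is solved by
$$
\Psi(x)=\int_0^xx\xi\,\sin\Big(\frac1\xi-\frac1x\Big)\,\xi^{14}f_h(\xi)\,d\xi .
$$
The corresponding function $\psi_h$ vanishes on $[-\rho/2,\rho/2]$, is smooth, and satisfies
$$
|\psi_h(x)|\le\frac2\rho\int_0^1r^{15}|f_h(rx)|\,dr .
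$$
By (4.7) and (4.8),
$$
\|\psi_h\|_2^2+h\|\psi_h\|_\infty^2\le Ch\rho^{-30}\le Ch^{-9}=Ch^{1-2j}.
$$
Theorem 4.3 now gives the optimality and the uniqueness.

**(c) Curvature.** We have $\varphi''=Y^{(8)}=x^{-1}\sin(1/x)+O(1)$, which is not integrable near $0$. Hence
$$
\int_{-S}^S\frac{|\varphi''|}{1+\varphi'^2}\,dx=\infty .
$$
This integral is both the total curvature of the projection and the total variation of $n$. Finally, $P^2$ has weighted degree $18$, so Lemma A.2 applies with $s=19$. ∎
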